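\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\ass}[2]{\vskip0.3cm\noindent{\bf #1.} {\sl #2}\vskip0.3cm\noindent}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\tr}{\mathop{\rm tr}}

\begin{document}
\title{Endoscopic descent by positivity, and the low-degree cohomology of arithmetic quotients of $E_8$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Introduction}

\medskip

The stabilisation of the trace formula, ordinary [A2] or twisted ([W], [MW]), is unconditional now that Halleck-Dub\'e has proved the missing cases of the weighted fundamental lemma [HD]. One of its main purposes is to describe the discrete spectrum by Arthur parameters [A1]. For a classical group, the stable term of the formula is computed by comparison with twisted $GL(N)$ [A3]. For $G_2$, triality is beginning to play the same role [GST]. For $E_8$ no such comparison exists, and the stable term is unknown. The formula can then show that certain representations occur, but it seems unable to show that there are no others.

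We show that it can, for every simply connected semisimple group, when one local component is a cohomological representation of a suitable type. The unknown term enters the multiplicities of different representations with opposite signs. Adding these multiplicities removes it, and nothing is lost, since they are non-negative.

Here is the result for $E_8$. Let $F\neq{\mathbb Q}$ be totally real, and let $G$ be a group of type $E_8$ over $F$ which is non-compact at exactly one real place $v$. The group $G(F_v)$ is either quaternionic or split. Both cases have the same finite adelic points, so a compact open subgroup $K$ defines two compact locally symmetric spaces $Y_K$ and $Y'_K$, of dimensions $112$ and $128$. Their cohomology consists of invariant forms below degree $24$, resp.\ $29$ [VZ]. Write $\beta_i$ for the $i$-th Betti number minus that of the compact dual. Theorems 5.1 and 5.2 say the following.

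\medskip

$\bullet$ Modulo invariant forms, every Hecke eigenclass of degree $<32$ on $Y_K$, or $<40$ on $Y'_K$, is a lift of a Hilbert cusp form of parallel weight $30$. Its Satake parameters satisfy Arthur's form of the Ramanujan conjecture at almost all places.

$\bullet$ For every $K$, we have $\beta_{24}(Y_K)=\beta_{32}(Y'_K)$ and $\beta_{29}(Y_K)=\beta_{29}(Y'_K)$.

$\bullet$ Along principal congruence subgroups of level prime to a fixed finite set, $\beta_{24}+\beta_{29}$ has the exact order of magnitude ${\rm vol}(Y_K)^{59/248}$.

\medskip

The general statement is Theorem 3.2. A cohomological unitary representation has a type $J$, which is a set of simple roots. We call $J$ odd when it satisfies an explicit condition modulo $2$. The theorem says that a discrete automorphic representation with one component of odd type comes from a proper endoscopic group. There is no hypothesis at any other place. For $E_8$, the type is odd exactly when it has a connected component $A_3$, $A_5$, $A_7$, $D_6$, $D_7$ or $E_7$.

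For one type in each of $F_4$, $E_6$, $E_7$, $E_8$, we obtain an exact formula (Theorem 4.2). The representations of this type fall into two classes. The sum of the two multiplicity spaces is the endoscopic transfer of a space of cusp forms on $PGL(2)$, as Arthur's multiplicity formula predicts. The unitarity of the corresponding $p$-adic packets of $F_4$ and $E_8$ follows, in every residual characteristic (Corollary 4.4).

These results fall short of Arthur's conjectures in two ways. We do not prove that a root number decides between the two classes. And we say nothing about types which are not odd, among them the discrete series.

The first section contains the local preparation. In the second, we write the multiplicities in terms of the stable trace formula. The positivity argument, which is the main point, is in the third section. The fourth treats the exceptional groups and the fifth their cohomology.

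The local theory we use is due to Vogan and Zuckerman [VZ], Salamanca-Riba [SR], and Adams and Johnson [AJ]. The role of the sign $s_\psi$ was brought out by Arthur [A1] and Kottwitz [K]. For classical groups, the endoscopic origin of low-degree cohomology is known as a consequence of the classification: see Rogawski [R] and Bergeron, Millson and M\oe glin [BMM]. Marshall [M] deduced growth exponents from it. Gerbelli-Gauthier [GG] used the fact that the term indexed by $s_\psi$ dominates the others, again within the classification. Our observation is that enough of this domination survives without any classification. Lifts from $PGL(2)$ to compact $F_4$ were constructed in level one by Shan [Sha].

\section{Real groups}

\subsection{Adams--Johnson packets}

Let $G$ be a connected reductive group over $\R$ which has an elliptic maximal torus. An infinitesimal character $\mu$ is {\it regular integral} if $\langle\mu,\check\alpha\rangle$ is a non-zero integer for every root $\alpha$. For an irreducible representation $\pi$, let $\Theta_\pi$ be its character, and let $\nu(\pi)$ be the norm of its Langlands exponent for a fixed invariant Euclidean structure. For a real group $L$, let $q(L)$ be half the dimension of the symmetric space of its derived group. We use four known results.

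\medskip

(1) Every irreducible unitary representation of $G(\R)$ with regular integral infinitesimal character is a module $A_{\mathfrak q}(\chi)$. Here $\mathfrak q$ is a parabolic subalgebra stable under a Cartan involution, with Levi subgroup $L$, and $\chi$ is a unitary character of $L(\R)$ in the good range. See [SR], and [NP] for these modules when $G(\R)$ is disconnected.

\medskip

(2) Let $A$ be a maximal split torus of $L$ and $M$ its centraliser in $G$. Then $A_{\mathfrak q}(\chi)$ is the Langlands quotient attached to a discrete series $\delta$ of $M(\R)$ and to the exponent $\rho_L|_A$. The simple roots of $M\cap L$ are compact, and they are simple for the chamber of the Harish-Chandra parameter of $\delta$ ([VZ], Theorem 6.16). In particular $\nu(A_{\mathfrak q}(\chi))\leq|\rho_L|$, with equality if and only if $L$ is quasi-split.

\medskip

(3) An {\it Adams--Johnson parameter} is an elliptic Arthur parameter $\psi$ with regular integral infinitesimal character. The group $\psi(SL(2))$ is principal in the Levi subgroup $\hat L$ which centralises $\psi(\C^\times)$. The packet $\Pi_\psi$ consists of modules $A_{\mathfrak q}(\chi)$ whose groups $L$ are dual to $\hat L$. Every pair $(\mathfrak q,\chi)$ of (1) arises in this way. The distribution
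$$\Theta_\psi=\sum_{A_{\mathfrak q}(\chi)\in\Pi_\psi}(-1)^{q(L)}\,\Theta_{A_{\mathfrak q}(\chi)}$$
is stable. If $G$ is quasi-split, the members for which $L$ is quasi-split form one $L$-packet, and this $L$-packet determines $\psi$.

\medskip

(4) Let $H$ be an endoscopic group having a maximal torus which is elliptic in $G$. Let $\psi_H$ be an Adams--Johnson parameter of $H$ whose infinitesimal character is regular integral for $G$. Then $\psi_H$ defines an Adams--Johnson parameter $\psi$ of $G$. The transfer of $\Theta_{\psi_H}$ is a linear combination of the characters of the members of $\Pi_\psi$.

\medskip

For (3) and (4), see [AJ], Theorems 2.13 and 2.21, [A1] \S5, [K] \S9 and [T] \S3.2. Here and below, an endoscopic group is replaced when necessary by an auxiliary central extension. All auxiliary data are chosen unitary.

\subsection{Stable combinations of unitary characters}

\ass{Lemma}{Suppose in addition that $G$ is quasi-split. The $\Theta_\psi$ are linearly independent. Let $\Theta$ be a finite linear combination of irreducible unitary characters with regular integral infinitesimal character. If $\Theta$ is stable, it is a linear combination of the $\Theta_\psi$.}

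Proof. By 1.1(2) and (3), the terms of $\Theta_\psi$ for which $\nu$ is maximal form an $L$-packet which determines $\psi$. This gives the independence.

Suppose $\Theta\neq0$, and choose $\pi$ in its support with $\nu(\pi)$ maximal. The character of a standard module is that of its Langlands quotient, plus characters with smaller $\nu$ ([BW] IV.4.13). So if $\nu(\pi')=\nu(\pi)$, the coefficient of $\pi'$ in $\Theta$ equals the coefficient of its standard module, when $\Theta$ is expanded in standard characters. A stable virtual character is a combination of stable standard characters ([ABV], Chapter 18). Therefore all members of the $L$-packet of $\pi$ have the same non-zero coefficient in $\Theta$. In particular they are all unitary.

This $L$-packet is obtained by letting $\delta$ run through a discrete series packet of a Levi subgroup $M$. Since $M$ is quasi-split, we can choose $\delta$ so that its chamber has no compact simple root. Write the corresponding member as $A_{\mathfrak q}(\chi)$, by 1.1(1). By 1.1(2), $M\cap L$ is a torus, so $L$ is quasi-split. By 1.1(3), the $L$-packet of $\pi$ is the set of leading terms of some $\Theta_\psi$.

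Subtracting a multiple of $\Theta_\psi$ removes this $L$-packet from $\Theta$. It introduces only unitary representations with smaller $\nu$. Only finitely many irreducible representations have a given infinitesimal character, so the process stops. $\square$

\subsection{Hermitian infinitesimal characters}

In this subsection $G$ is any connected reductive group over $\R$. Let $X^*$ be the character lattice of its based root datum, $W$ the Weyl group, and $\sigma_G$ the Galois action on $X^*$, extended $\C$-linearly. We call $\mu\in X^*\otimes\C$ {\it Hermitian} if $-\sigma_G(\bar\mu)\in W\mu$. The infinitesimal character of a unitary representation is Hermitian.

Let $H$ be an endoscopic group. We have $W_H\subset W$ and $\sigma_H\in W\sigma_G$. Transfer sends an infinitesimal character $\mu_H$ to $\mu=\mu_H+\mu^*$. The term $\mu^*$ is fixed by $W_H$, and it is Hermitian for $H$ because the auxiliary data are unitary.

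\ass{Lemma}{Suppose that $\mu_H$ is Hermitian. Then $\mu$ is Hermitian. If moreover $G$ has an elliptic maximal torus and $\mu$ is regular integral, then $H$ has a maximal torus which is elliptic in $G$.}

Proof. There is $u\in W_H$ with $-u\sigma_H(\bar\mu)=\mu$. This gives the first assertion.

Let $V$ be the real span of the roots of $G$. Under the further hypotheses, $-\sigma_G$ acts on $V$ as an element of $W$, and hence so does $-u\sigma_H$. The latter fixes the projection of $\mu$ to $V\otimes\C$, which is real and regular. So $u\sigma_H$ acts on $V$ by $-1$. In particular it negates the roots of $H$. Hence $H$ has an elliptic maximal torus, on which the Galois action is $u\sigma_H$. This torus is elliptic in $G$. $\square$

\subsection{The simply connected case}

Now let $G$ be semisimple and simply connected over $\R$, with an anisotropic maximal torus $T$. Fix a set $\Delta$ of simple roots. Let $\Lambda=X^*(T)$ be the weight lattice and $\check\Lambda=X_*(T)$ the coroot lattice.

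Choose $x_0\in T(\R)$ such that $ad_{x_0}$ is a Cartan involution, and put
$$X=\{x\in T(\C);\ x^2=x_0^2\}.$$
Then $H^1(\R,G)$ identifies with $X/W$ [AT]. The pure inner form $G_x$ has Cartan involution $ad_x$. A root $\alpha$ is compact for $x$ if $\alpha(x)=1$, and non-compact if $\alpha(x)=-1$.

The set $X$ is a torsor under $T[2]=\check\Lambda/2\check\Lambda$. The dual of this group is $\hat T[2]=\Lambda/2\Lambda$, which we write additively. For $s\in\Lambda/2\Lambda$ and $x\in X$, let $\langle s,x\rangle=\pm1$ be the pairing of $s$ with $xx_0^{-1}$.

Fix a dominant regular $\lambda\in\Lambda$, and put $\Delta_\lambda=\{\alpha\in\Delta;\langle\lambda,\check\alpha\rangle=1\}$. For $I\subset\Delta_\lambda$, let $\mathfrak q_I$ be the standard parabolic subalgebra attached to $I$, and $W_I$ the Weyl group of its Levi factor. For $x\in X$, let $\pi(I,x)$ be the representation $A_{\mathfrak q_I}(\lambda-\rho)$ of the connected group $G_x(\R)$.

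We call $(I,x)$ {\it reduced} if each connected component of $I$ contains a simple root which is non-compact for $x$. The classification of [VZ] and [SR] reads as follows.

\medskip

(1) The irreducible unitary representations of the groups $G_x(\R)$, $x\in X/W$, with infinitesimal character $\lambda$, correspond bijectively to the reduced pairs $(J,x)$, with $x$ taken modulo $W_J$. For an arbitrary pair $(I,x)$, we have $\pi(I,x)=\pi(J,x)$, where $J$ is the union of the components of $I$ which contain a non-compact root.

\medskip

When $(J,x)$ is reduced, we call $J$ the {\it type} of $\pi(J,x)$.

The Adams--Johnson parameters with infinitesimal character $\lambda$ are indexed by the subsets $I\subset\Delta_\lambda$. The centraliser of $\psi_I$ in the adjoint group $\hat G$ is
$$S_I=\{s\in\Lambda/2\Lambda;\ \langle s,\check\alpha\rangle\text{ is even for all }\alpha\in I\}.$$
It contains the class $s_I$ of $2\rho_I$, the sum of the positive roots generated by $I$. This is Arthur's element $s_\psi$. Note that $(2\rho_I)(x)=(-1)^{q(L)}$, where $L$ is the Levi subgroup of $\mathfrak q_I$ in $G_x$.

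A pair $(H,\psi_H)$ as in 1.1(4), with infinitesimal character $\lambda$, determines a set $I$. Its endoscopic element determines an element $s\in S_I$. The precise form of 1.1(4) is the following ([K] \S9, [T] \S3.2).

\medskip

(2) The transfer of $\Theta_{\psi_H}$ to the family of the groups $G_x(\R)$ is
$$\gamma\sum_{x\in X/W_I}\langle s+s_I,x\rangle\,\Theta_{\pi(I,x)},$$
where $\gamma=\gamma(H,\psi_H)$ is a non-zero constant which depends on the normalisation of the transfer factor.

\section{The stable trace formula}

\subsection{The discrete part}

Let $F$ be a number field with ring of ad\`eles $\A$, and let $G$ be a connected reductive group over $F$. Let $\zeta$ be an infinitesimal character at the archimedean places. Let $c$ be a family of Satake parameters, taken up to modification at finitely many places. Write $I^G_{\zeta,c}$ for the contribution of $(\zeta,c)$ to the discrete part of the trace formula. We take it for the $K$-group attached to $G$, with a unitary central character where one is needed.

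This distribution is a combination of unitary characters. If $\zeta$ is regular at one place, it is the trace on the corresponding part of the discrete spectrum. Indeed, the other terms involve a non-trivial Weyl element which fixes the infinitesimal character.

The stabilisation is the identity
$$(1)\qquad I^G_{\zeta,c}(f)=\sum_H\iota(G,H)\sum_{(\zeta',c')\mapsto(\zeta,c)}S^H_{\zeta',c'}(f^H).$$
Here $H$ runs through the elliptic endoscopic data, the sums are finite for a given $f$, and the $S^H_{\zeta',c'}$ are stable. For quasi-split $G$, formula (1) defines $S^G_{\zeta,c}$ by induction, and the theorem is that this distribution is stable. See [A2] and [MW] X.8.1; for the decomposition according to $(\zeta,c)$, see also [A3] \S3.3 and [Sh2]. The weighted fundamental lemma assumed in these references is proved in [HD].

\subsection{The stable terms at a real place}

Fix a real place $v$ of $F$. We write $\A^v$ for the ad\`eles away from $v$.

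\ass{Proposition}{Let $G$ be quasi-split.

(i) If $S^G_{\zeta,c}\neq0$, then $\zeta_v$ is Hermitian.

(ii) Suppose that $G$ has an elliptic maximal torus over $F_v$ and that $\zeta_v$ is regular integral. For every test function $f^v$ on $G(\A^v)$, the distribution $f_v\mapsto S^G_{\zeta,c}(f_vf^v)$ on $G(F_v)$ is a linear combination of the $\Theta_\psi$.}

Proof. We argue by induction on the dimension of the derived group. By 2.1(1), $S^G_{\zeta,c}$ is $I^G_{\zeta,c}$ minus a combination of transfers of terms $S^H_{\zeta',c'}$, with $H$ proper. So (i) follows from the first assertion of Lemma 1.3.

For (ii), consider a non-zero term $S^H_{\zeta',c'}$. By (i) and Lemma 1.3, $H$ has a maximal torus over $F_v$ which is elliptic in $G$. By induction, this term is, at $v$, a combination of distributions $\Theta_{\psi_H}$. By 1.1(4), its transfer is a combination of unitary characters. Hence the distribution in (ii) is a combination of unitary characters. It is stable, so Lemma 1.2 applies. $\square$

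\medskip

We write $b^G_{\zeta,c}(\psi;f^v)$ for the coefficient of $\Theta_\psi$ in (ii). It is well defined by Lemma 1.2, and it is stable in $f^v$.

\subsection{A formula for the multiplicities}

From now on, $G$ is semisimple and simply connected over $F$, and it has an anisotropic maximal torus over $F_v$. We use the notation of 1.4 at the place $v$.

By the theorems of Kneser, Harder and Chernousov, $H^1(F_w,G)$ is trivial for finite $w$, and $H^1(F,G)=\prod_{w\text{ real}}H^1(F_w,G)$. So each $x\in X$ defines a pure inner form $G_x$ over $F$, which is the form of 1.4 at $v$ and satisfies $G_x(\A^v)=G(\A^v)$. These forms are components of the $K$-group of $G$. We use test functions supported on them.

For a reduced pair $(J,x)$, put
$$M(J,x)={\rm Hom}_{G_x(F_v)}\bigl(\pi(J,x),L^2_{disc}(G_x(F)\backslash G_x(\A))\bigr).$$
This is a unitary representation of $G(\A^v)$. Fix $(\zeta,c)$ with $\zeta_v=\lambda$. For a test function $f$ on $G(\A^v)$, let $m(J,x;f)$ be the trace of $f$ on the $(\zeta,c)$-part of $M(J,x)$.

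For $I\subset\Delta_\lambda$ and $s\in S_I$, put
$$(1)\qquad a(I,s;f)=\sum\iota(G,H)\,\gamma(H,\psi_H)\,b^H_{\zeta',c'}(\psi_H;f^H).$$
The sum runs over the $(H,\zeta',c')$ of 2.1(1), and over the $\psi_H$ for which $(H,\psi_H)$ gives $(I,s)$ as in 1.4. Only data whose endoscopic element is conjugate to $s$ occur in it. In particular, the stable term of the quasi-split form of $G$ occurs only when $s=0$.

Let $N(J)$ be the set of elements of $\Delta_\lambda$ which are orthogonal to all elements of $J$. Let $N(J,x)$ be the subset of those which are compact for $x$.

\ass{Proposition}{For every reduced pair $(J,x)$, we have
$$(2)\qquad m(J,x;f)=\sum_{J'\subset N(J,x)}\ \sum_{s\in S_{J\cup J'}}\langle s+s_{J\cup J'},x\rangle\,a(J\cup J',s;f).$$}

Proof. Apply 2.1(1) to $f_vf$, and view both sides as distributions in $f_v$. By Proposition 2.2(i) and Lemma 1.3, only groups $H$ with an anisotropic maximal torus over $F_v$ contribute. By Proposition 2.2(ii) and 1.4(2), the right side is
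$$\sum_{I\subset\Delta_\lambda}\ \sum_{s\in S_I}a(I,s;f)\sum_{y\in X/W_I}\langle s+s_I,y\rangle\,\Theta_{\pi(I,y)}.$$
By 1.4(1), we have $\pi(I,y)=\pi(J,x)$ if and only if $I=J\cup J'$ with $J'\subset N(J,x)$, and $y\in W_Ix$. On the left side, the coefficient of $\Theta_{\pi(J,x)}$ is $m(J,x;f)$. $\square$

\section{Positivity}

\subsection{An average of multiplicities}

Let $J\subset\Delta_\lambda$. Let $E(J)$ be the union of $N(J)$ and of the set of isolated vertices of the Dynkin diagram of $J$. Let $R(J)$ be the subgroup of $\Lambda/2\Lambda$ generated by the classes of the elements of $E(J)$.

\ass{Proposition}{Let $(J,x)$ be reduced. There are elements $x_1=x,x_2,\dots,x_n$ of $X$ such that each $(J,x_i)$ is reduced and such that, for all $(\zeta,c)$ and $f$,
$$\frac1n\sum_{i=1}^nm(J,x_i;f)=\sum_{J'\subset N(J,x)}\ \sum_{\substack{s\in S_{J\cup J'}\\ s\in s_J+R(J)}}\langle s+s_{J\cup J'},x\rangle\,a(J\cup J',s;f).$$}

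Proof. Let $U\subset T[2]$ be the annihilator of $R(J)$. Thus $U$ consists of the $y$ with $\alpha(y)=1$ for all $\alpha\in E(J)$. Let $U_J$ be the subgroup generated by the $\check\beta(-1)$ for $\beta\in J$. If $\alpha\in E(J)$ and $\beta\in J$, then $\langle\alpha,\check\beta\rangle$ is $0$ or $2$. Hence $U_J\subset U$.

For $y\in U$, we have $N(J,xy)=N(J,x)$. Let $\Phi(y)$ be the right side of 2.3(2) with $x$ replaced by $xy$. This makes sense even if $(J,xy)$ is not reduced. Each element $s+s_{J\cup J'}$ which occurs in it belongs to $S_J$, so it is trivial on $U_J$. Therefore $\Phi$ is a function on $U/U_J$. We claim:

\medskip

(1) every class in $U/U_J$ contains an element $y$ such that $(J,xy)$ is reduced.

\medskip

Take any $y$ in the class, and let $J_0$ be a component of $J$. If $J_0$ is a single vertex, it belongs to $E(J)$. It is then non-compact for $xy$, as it is for $x$.

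Suppose that $J_0$ has at least two vertices, and that all are compact for $xy$. On any edge of a Dynkin diagram, one of the two Cartan integers is $-1$. So there are $\alpha,\beta\in J_0$ with $\langle\alpha,\check\beta\rangle=-1$. Multiplying $y$ by $\check\beta(-1)$ makes $\alpha$ non-compact, and changes nothing on the other components. This proves (1).

Choose such representatives $y_1=1,y_2,\dots,y_n$ of $U/U_J$, and put $x_i=xy_i$. By Proposition 2.3, $\Phi(y_i)=m(J,x_i;f)$. Now take the average of $\Phi$ over $U$. The term indexed by $(J',s)$ survives if and only if $s+s_{J\cup J'}\in R(J)$. But $s_{J\cup J'}=s_J+s_{J'}$, and $s_{J'}\in R(J)$. This gives the formula. $\square$

\subsection{The descent theorem}

We say that $J$ is {\it odd} if $s_J\notin R(J)$. This means that $2\rho_J$ is not congruent, modulo $2\Lambda$, to a sum of elements of $E(J)$.

\ass{Theorem}{Let $G$ be a simply connected semisimple group over a number field $F$. Let $v$ be a real place at which $G$ has an anisotropic maximal torus. Let $\pi$ be a discrete automorphic representation of $G(\A)$, with infinitesimal character $\zeta$ and Satake parameters $c$. Suppose that $\pi_v$ has regular integral infinitesimal character and that its type $J$ is odd.

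Then there are a proper elliptic endoscopic datum $H$ and a pair $(\zeta',c')$ mapping to $(\zeta,c)$, such that $S^H_{\zeta',c'}\neq0$. The endoscopic element of $H$ is conjugate to an element of $s_J+R(J)$.

In particular, $\pi$ is a weak lift of a discrete automorphic representation of $H$, or of an iterated elliptic endoscopic group of $H$.}

Proof. Write $\pi_v=\pi(J,x)$, with $G_x=G$. The left side of Proposition 3.1 is an average of characters of admissible semisimple representations of $G(\A^v)$. The first of them is non-zero. So the left side is a non-zero distribution, and some $a(J\cup J',s;\cdot)$ with $s\in s_J+R(J)$ is non-zero. Since $J$ is odd, $s\neq0$. The first assertion now follows from 2.3(1).

Apply 2.1(1) to $H$. Either $I^H_{\zeta',c'}$ is non-zero, or a stable term of a proper elliptic endoscopic group of $H$ is non-zero. After finitely many steps, we reach a non-zero discrete part. It is a trace on the discrete spectrum, because the infinitesimal character at $v$ is regular. $\square$

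\subsection{Examples}

Suppose that $G$ is of type $F_4$, $E_6$ or $E_8$. The Cartan matrix has odd determinant, so the simple roots form a basis of $\Lambda/2\Lambda$. Hence $J$ is odd if and only if $2\rho_J$ has an odd coefficient at a vertex which is not isolated. For $E_8$, this means that $J$ has a component of type $A_3$, $A_5$, $A_7$, $D_6$, $D_7$ or $E_7$. For $E_6$ the list is $A_3$, $A_5$, and for $F_4$ it is $B_2$, $B_3$.

In $E_8$, the types $D_7$, $A_7$, $A_4+A_3$ and $E_7$ have $R(J)=0$. So $H$ is determined. It is of type $D_8$ in the first three cases, and of type $E_7+A_1$ in the last.

\medskip

{\bf Remark.} The isolated vertices must be treated separately. Changing the sign of $x$ on such a vertex makes a factor of $L$ compact. The representation then has a smaller type, and its multiplicity receives further unknown terms.

\section{An exact formula for the exceptional groups}

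\subsection{The endoscopic group}

In this section $G$ is moreover absolutely simple, of type $F_4$, $E_6$, $E_7$ or $E_8$. Let $\varpi$ be the highest short root. It is the fundamental weight attached to a simple root $\alpha_0$, and its coroot $\check\varpi$ is the highest root of $\hat G$. Put $J=\Delta-\{\alpha_0\}$, and let $h$ be the Coxeter number. The data are as follows.
$$\begin{array}{c|cccc}
G&F_4&E_6&E_7&E_8\\ \hline
J&B_3&A_5&D_6&E_7\\
-\langle2\rho_J,\check\alpha_0\rangle&9&9&15&27\\
h&12&12&18&30
\end{array}$$
The condition $J\subset\Delta_\lambda$ means that $\lambda=\rho+r\varpi$ for an integer $r\geq0$. We assume this.

The set $E(J)$ is empty. The group $S_J$ has order $2$, and is generated by the class of $\varpi$, that is, by $s=\varpi(-1)\in\hat T$. The table shows that $s_J=s$. So $J$ is odd.

Let $\hat H$ be the identity component of the centraliser of $s$. Its simple roots are $\check\varpi$ and the $\check\alpha$ for $\alpha\in J$. Its centre is $\{1,s\}$. We have:

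\medskip

(1) up to equivalence, there is only one endoscopic datum $H$ with element $s$, and $\iota(G,H)=1/2$.

\medskip

Indeed, an element of the centraliser of $s$ can be modified by $\hat H$ so as to preserve a Borel pair of $\hat H$ with torus $\hat T$. It then fixes $\check\varpi$. So its image in $W$ lies in $W_J$, and the element belongs to $\hat H$. Thus the centraliser is connected.

Since $\hat G$ is adjoint, the group $\mathcal H$ of the datum must then be the centraliser of $s$ in ${}^LG$. It equals $\hat H\rtimes W_F={}^LH$, and the datum has no outer automorphism. So $\iota(G,H)$ is the ratio of the Tamagawa numbers of $G$ and $H$, which are $1$ and $2$. This proves (1).

Let $D$ be the normal subgroup of $H$ with simple roots $J$. It is quasi-split and simply connected. The quotient map $p:H\to H/D=PGL(2)$ is dual to the inclusion of the group $SL(2,\C)$ attached to $\check\varpi$. The maximal torus of a Borel subgroup of $D$ is an induced torus. Hence $p$ is surjective on points over $F$, over each $F_w$, and over $\A$.

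Let $\tau$ be a cuspidal representation of $PGL(2,\A)$. Then $\tau\circ p$ is an automorphic representation of $H(\A)$. At almost every $w$, with $q_w$ the order of the residue field, the image in ${}^LG$ of its Satake parameter is
$$(2)\qquad c(\tau_w)\,q_w^{\rho_J}\rtimes{\rm Frob}_w.$$
Here $c(\tau_w)$ lies in the above group $SL(2,\C)$.

\subsection{The multiplicity formula}

\ass{Theorem}{(i) For $(J,x)$ reduced, the isomorphism class of $M(J,x)$ depends only on the sign $\varpi(x)=\pm1$. Both signs occur. Write $M_+$ and $M_-$ for the two representations of $G(\A^v)$ so obtained.

(ii) The transfer factor away from $v$ can be normalised so that the following holds for all $(\zeta,c)$. The trace of $f$ on the $(\zeta,c)$-part of $M_+\oplus M_-$ is
$$\sum_\tau\tr(\tau^v\circ p)(f^H).$$
The sum is over the cuspidal representations $\tau$ of $PGL(2,\A)$ such that $\tau_v$ is the discrete series of weight $h+2r$, and such that the invariants of $\tau\circ p$ map to $(\zeta,c)$.

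In particular, every discrete automorphic representation of $G(\A)$ whose component at $v$ is of type $J$ has the Satake parameters 4.1(2), for some such $\tau$.}

Proof. Since $N(J)$ is empty and $s_J=s$, formula 2.3(2) reads
$$(1)\qquad m(J,x;f)=\langle s,x\rangle\,a(J,0;f)+a(J,s;f).$$
We have $\langle s,x\rangle=\varpi(x)\varpi(x_0)^{-1}$. Together with 3.1(1), this proves (i). It also shows that the trace in (ii) is $2a(J,s;f)$. It remains to compute this term.

By 4.1(1), only the datum $H$ occurs in 2.3(1). Only one parameter $\psi_H$ occurs as well. Indeed, an element of $\hat G$ which conjugates two such parameters preserves their common centraliser $\{1,s\}$, so it belongs to $\hat H$.

The packet of $\psi_H$ on $H(F_v)$ has one member $\pi_H=\tau_0\circ p$. Here $\tau_0$ is the discrete series with Harish-Chandra parameter $\langle\lambda,\check\varpi\rangle=h-1+2r$, so its weight is $h+2r$.

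The representation $\pi_H$ belongs to no other Adams--Johnson packet. To see this, write it as $A_{\mathfrak q}(\chi)$. The group $L$ contains $D$, since the non-compact group $D(F_v)$ acts trivially. It differs from $H$, since $\pi_H$ is not a character. So $L$ is quasi-split, and the last assertion of 1.1(3) determines the parameter. Therefore $b^H_{\zeta',c'}(\psi_H;\cdot)$ is, up to a fixed sign, the coefficient of $\Theta_{\pi_H}$ in $S^H_{\zeta',c'}$.

Apply 2.1(1) to $H$, and consider a proper elliptic endoscopic datum of $H$. By Proposition 2.2, Lemma 1.3 and 1.1(4), its contribution at $v$ involves only packets whose parameter centralises a non-central element of $\hat H$. But the centraliser of $\psi_H$ is the centre of $\hat H$. So this contribution does not involve $\pi_H$. The coefficient of $\Theta_{\pi_H}$ in $S^H_{\zeta',c'}$ is thus its coefficient in the discrete spectrum of $H$.

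By strong approximation, an automorphic representation of $H(\A)$ which is trivial on $D(F_v)$ is trivial on $D(\A)$. So the part of the discrete spectrum with component $\pi_H$ at $v$ is the sum of the $\tau\circ p$ with $\tau_v=\tau_0$. Each such $\tau$ is cuspidal and has multiplicity one.

Finally $2\iota(G,H)=1$. The remaining constant $\pm\gamma(H,\psi_H)$ does not depend on $(\zeta,c)$ or on $f$. We absorb it in the transfer factor away from $v$. $\square$

\subsection{Complements for $F_4$ and $E_8$}

Suppose that $G$ is of type $F_4$ or $E_8$. It is then split at every finite place. We have:

\medskip

(1) the parameters 4.1(2), given for almost all $w$, determine $\tau$.

\medskip

Put $t=\tr c(\tau_w)$ and $t_0=q_w^{1/2}+q_w^{-1/2}$. By unitarity, $t\in[-t_0,t_0]$. As a representation of $\hat H$, the quotient of the Lie algebra of $\hat G$ by that of $\hat H$ is $\C^2\otimes V$, with $\dim V=14$ or $56$. Since $s_J=s$, the weights of $2\rho_J$ on $V$ are odd. So the trace $d$ of $q_w^{\rho_J}$ on $V$ is at least $7t_0$.

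The trace of 4.1(2) in the adjoint representation is $t^2+dt$ plus a constant. This function of $t$ is strictly increasing on $[-t_0,t_0]$. Hence 4.1(2) determines $t$, and (1) follows from strong multiplicity one.

Theorem 4.2 therefore takes the form
$$(2)\qquad M_+\oplus M_-\simeq\bigoplus_\tau\Pi(\tau),\qquad\tr\Pi(\tau)(f)=\tr(\tau^v\circ p)(f^H),$$
where each $\Pi(\tau)$ is a unitary representation of $G(\A^v)$, possibly zero.

Let $w$ be finite, and let $P_J$ be the standard parabolic subgroup of $G$ over $F_w$ attached to $J$. Its Levi factor is also a Levi subgroup of $H$. Transfer commutes with parabolic induction. So, for the standard transfer factor:

\medskip

(3) if $\tau_w$ is the principal series attached to a character $\chi$ of $F_w^\times$, the transfer of the character of $\tau_w\circ p$ is the character of ${\rm Ind}_{P_J}^G(\chi\circ\varpi)$.

\subsection{The $p$-adic packets}

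\ass{Corollary}{Let $k$ be a finite extension of ${\mathbb Q}_\ell$, for any prime $\ell$. Let $G$ be the split group of type $F_4$ or $E_8$ over $k$, and let $\delta$ be a discrete series representation of $PGL(2,k)$. Then the transfer to $G(k)$ of the character of $\delta\circ p$ is a scalar multiple of the character of a unitary representation of finite length.}

Proof. Choose a totally real field $F$ with $F_w=k$, and take $G$ split over $F$. By limit multiplicities in the weight aspect [Sh1], there is a cuspidal $\tau$ with the following properties: $\tau_w=\delta$; $\tau$ is unramified at the other finite places; and $\tau$ is a discrete series of weight at least $h$ at each real place.

The character of $\Pi(\tau)$ is the product of the local transfers. At the places other than $v$ and $w$, these are non-zero, by 4.3(3) and 1.4(2). Choose an irreducible representation, away from $v$ and $w$, which has a non-zero coefficient in their product. Its multiplicity space in $\Pi(\tau)$ is a unitary representation of $G(k)$. The character of this space is a non-zero multiple of the transfer at $w$. That transfer is a finite combination of irreducible characters ([MW] XI), so the length is finite. $\square$

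\section{The cohomology of $E_8$}

\subsection{The first non-invariant classes}

Let $F\neq{\mathbb Q}$ be totally real. Let $G$ and $G'$ be the groups of type $E_8$ over $F$ which are compact at the real places other than $v$, and which are respectively quaternionic and split at $v$. They are two of the groups $G_x$, and they have the same finite adelic points. Let $K$ be a compact open subgroup of the latter. By strong approximation, $K$ defines connected compact locally symmetric orbifolds $Y_K$ and $Y'_K$. We take cohomology with complex coefficients.

\ass{Theorem}{(i) Consider a system of Hecke eigenvalues which occurs, modulo invariant forms, in $H^i(Y_K)$ with $i<32$, or in $H^i(Y'_K)$ with $i<40$. Then there is a cuspidal representation $\tau$ of $PGL(2,\A)$, holomorphic of parallel weight $30$, such that the Satake parameters of the system are $c(\tau_w)q_w^{\rho_J}$ for almost all $w$. The $c(\tau_w)$ are conjugate into $SU(2)$.

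(ii) We have $\beta_{24}(Y_K)=\beta_{32}(Y'_K)$ and $\beta_{29}(Y_K)=\beta_{29}(Y'_K)$.

(iii) The sum $\beta_{24}(Y_K)+\beta_{29}(Y_K)$ equals $\sum_\tau d(\tau,K)$, where $\tau$ runs through the representations of parallel weight $30$. Here $d(\tau,K)$ is the dimension of the subspace of $\Pi(\tau)$ fixed by $K$ and by the compact groups $G(F_w)$, for $w$ real and different from $v$.}

Proof. Take $\lambda=\rho$. By Matsushima's formula, the cohomology is a sum over the representations $\pi(I,x)$, with $(I,x)$ reduced. Let $L$ be the Levi subgroup of $\mathfrak q_I$ in $G_x$. By [VZ], the cohomology of $\pi(I,x)$ is that of the compact dual of the symmetric space of $L$, shifted by $q(G_x)-q(L)$. This compact dual has cohomology only in even degrees. We have $q(G)=56$ and $q(G')=64$.

The type $I=\Delta$ gives the invariant forms. Any type other than $\Delta$ and $J=E_7$ is contained in one of
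$$D_7,\quad E_6+A_1,\quad A_7,\quad D_5+A_2,\quad A_6+A_1,\quad A_4+A_3,\quad A_4+A_2+A_1.$$
For these, $q(L)$ is at most $24$, $21$, $16$, $14$, $13$, $10$, $9$ respectively. So they contribute nothing in the degrees considered in (i).

For the type $J$, identify $X$ with the root lattice modulo $2$. The group $G$ corresponds to the $120$ classes of roots, and $G'$ to the $135$ other non-zero classes. The class of $\varpi$ does not give a reduced pair. The other classes form four orbits under $W_J$:
$$\begin{array}{c|cc|cc}
&\multicolumn{2}{c|}{G}&\multicolumn{2}{c}{G'}\\ \hline
\text{size of the orbit}&63&56&63&72\\
\varpi(x)&+&-&+&-\\
q(L)&32&27&32&35\\
\text{lowest degree}&24&29&32&29
\end{array}$$
Let $m_\pm$ be the dimension of the subspace of $M_\pm$ fixed by $K$ and by the compact real factors. The table and Theorem 4.2(i) give
$$\beta_{24}(Y_K)=m_+=\beta_{32}(Y'_K),\qquad\beta_{29}(Y_K)=m_-=\beta_{29}(Y'_K).$$
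This is (ii).

Now apply 4.3(2), and let $\tau$ contribute to these fixed subspaces. At each real place $w$, the infinitesimal character of $\tau_w\circ p$ maps to $\rho$. It has the form $\rho_J+\frac{k}{2}\varpi$, while $\rho=\rho_J+\frac{29}{2}\varpi$. Comparing the values of the invariant quadratic form gives $k=\pm29$. Since $\tau_w$ is infinite-dimensional and unitary, it is the discrete series of weight $30$. This proves (iii) and the first part of (i). The last assertion of (i) is the Ramanujan conjecture for Hilbert modular forms [B]. $\square$

\subsection{The exact growth}

Suppose that $K=\prod_wK_w$. Let $S$ be a sufficiently large finite set of finite places, so that in particular $K_w$ is hyperspecial outside $S$. For an ideal $\mathfrak n$ prime to $S$, let $K(\mathfrak n)\subset K$ be the principal congruence subgroup, and let $N$ be the norm of $\mathfrak n$. The volume of $Y_{K(\mathfrak n)}$ has the order of magnitude $N^{248}$.

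\ass{Theorem}{There are $C_1,C_2>0$ such that, for all $\mathfrak n$ prime to $S$ with $N$ large enough,
$$C_1N^{59}\leq\beta_{24}(Y_{K(\mathfrak n)})+\beta_{29}(Y_{K(\mathfrak n)})\leq C_2N^{59}.$$}

Proof. We use the following theorem of Ferrari ([F], Th\'eor\`eme 3.2.3). It follows by homogeneity from the fundamental lemma for Lie algebras. Let $w\notin S$, and give volume $1$ to the hyperspecial subgroups. Then the characteristic function of the principal congruence subgroup of level $w^n$ in $G(F_w)$ transfers to $q_w^{-n(\dim G-\dim H)/2}$ times the analogous function on $H(F_w)$.

Here $\dim G-\dim H=112$. So, outside $S$, the idempotent of $K(\mathfrak n)$ transfers to $u(\mathfrak n)$ times the idempotent of the principal congruence subgroup of $H$. The number $u(\mathfrak n)$ is $N^{-56}$ times the ratio of the two indices. Its order of magnitude is $N^{56}$.

The map $p$ sends the principal congruence subgroup of $H$ onto that of $PGL(2)$. Let $e(\tau,\mathfrak n)$ be the dimension of the subspace of $\bigotimes_{w\notin S,\,w\text{ finite}}\tau_w$ fixed by the latter. At each compact real place, 1.4(2) shows that the trivial representation has a fixed non-zero coefficient in the transfer of $\tau_w\circ p$. Let $f_w$ be the idempotent of $K_w$. By 4.3(2), there is $C>0$, independent of $\tau$ and $\mathfrak n$, such that
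$$(1)\qquad d(\tau,K(\mathfrak n))=C\,u(\mathfrak n)\,e(\tau,\mathfrak n)\prod_{w\in S}\bigl|\tr(\tau_w\circ p)(f_w^H)\bigr|.$$

Fix compact open subgroups of $PGL(2,F_w)$ for $w\in S$. By the classical dimension formula, the space of cusp forms of weight $30$, with this level at $S$ and with level $\mathfrak n$ outside $S$, has dimension of the order of $N^3$ for large $N$.

For $w\in S$, the factor of (1) is at most a constant times the dimension of the subspace of $\tau_w$ fixed by a suitable compact open subgroup. Summing over $\tau$ and using Theorem 5.1(iii) gives the upper bound.

For the lower bound, keep only the $\tau$ which are unramified at $S$. By 4.3(3), the factor at $w\in S$ is then the dimension of the space of $K_w$-fixed vectors in ${\rm Ind}_{P_J}^G(\chi\circ\varpi)$, with $\chi$ unramified. This space contains a non-zero function supported on $P_J(F_w)K_w$. So the factor is at least $1$. $\square$

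\medskip

{\bf Remark.} The upper bound applies in the same way to the compact congruence quotients of the Cayley hyperbolic plane. There $G$ is of type $F_4$, with $q(G)=8$ and real rank one. Cohomology in degree $5$ requires $q(L)$ to be odd and at least $3$. This forces $L_{der}=Spin(6,1)$, which is the type $J$ of 4.1. Since $\dim G-\dim H=28$, the fifth Betti number is $O(N^{17})$, for a volume of order $N^{52}$. All Hecke eigenclasses in this degree are lifts of Hilbert cusp forms of parallel weight $12$.

\bigskip

{\bf Bibliography}

\medskip

[ABV] J. Adams, D. Barbasch, D. Vogan: {\it The Langlands classification and irreducible characters for real reductive groups}, Progress in Math. 104 (1992)

[AJ] J. Adams, J. Johnson: {\it Endoscopic groups and packets of non-tempered representations}, Compositio Math. 64 (1987)

[AT] J. Adams, O. Ta\"{\i}bi: {\it Galois and Cartan cohomology of real groups}, Duke Math. J. 167 (2018)

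[A1] J. Arthur: {\it Unipotent automorphic representations: conjectures}, Ast\'erisque 171--172 (1989)

[A2] J. Arthur: {\it A stable trace formula I, II, III}, J. Inst. Math. Jussieu 1 (2002), Invent. Math. 143 (2001), Annals of Math. 158 (2003)

[A3] J. Arthur: {\it The endoscopic classification of representations}, AMS Colloquium Publ. 61 (2013)

[BMM] N. Bergeron, J. Millson, C. M\oe glin: {\it The Hodge conjecture and arithmetic quotients of complex balls}, Acta Math. 216 (2016)

[B] D. Blasius: {\it Hilbert modular forms and the Ramanujan conjecture}, in Noncommutative geometry and number theory, Vieweg (2006)

[BW] A. Borel, N. Wallach: {\it Continuous cohomology, discrete subgroups, and representations of reductive groups}, second edition, AMS (2000)

[F] A. Ferrari: {\it Th\'eor\`eme de l'indice et formule des traces}, Manuscripta Math. 124 (2007)

[GST] W. T. Gan, S. W. Shin, Y. Takanashi: {\it Twisted endoscopy and triality}, arXiv:2612.41383

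[GG] M. Gerbelli-Gauthier: {\it Limit multiplicity for unitary groups and the stable trace formula}, Algebra and Number Theory 17 (2023)

[HD] C. Halleck-Dub\'e: {\it The weighted fundamental lemma for non-split groups}, arXiv:2611.26750

[K] R. Kottwitz: {\it Shimura varieties and $\lambda$-adic representations}, in Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press (1990)

[M] S. Marshall: {\it Endoscopy and cohomology growth on $U(3)$}, Compositio Math. 150 (2014)

[MW] C. M\oe glin, J.-L. Waldspurger: {\it Stabilisation de la formule des traces tordue}, Progress in Math. 316--317 (2016)

[NP] A. Nair, D. Prasad: {\it Cohomological representations for real reductive groups}, J. London Math. Soc. 104 (2021)

[R] J. Rogawski: {\it Automorphic representations of unitary groups in three variables}, Annals of Math. Studies 123 (1990)

[SR] S. Salamanca-Riba: {\it On the unitary dual of real reductive Lie groups and the $A_{\mathfrak q}(\lambda)$ modules: the strongly regular case}, Duke Math. J. 96 (1999)

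[Sha] Y. Shan: {\it Exceptional theta correspondence $F_4\times PGL_2$ for level one automorphic representations}, preprint (2025)

[Sh1] S. W. Shin: {\it Automorphic Plancherel density theorem}, Israel J. Math. 192 (2012)

[Sh2] S. W. Shin: {\it Weak transfer from classical groups to general linear groups}, Essential Number Theory 3 (2024)

[T] O. Ta\"{\i}bi: {\it Arthur's multiplicity formula for certain inner forms of special orthogonal and symplectic groups}, J. Eur. Math. Soc. 21 (2019)

[VZ] D. Vogan, G. Zuckerman: {\it Unitary representations with non-zero cohomology}, Compositio Math. 53 (1984)

[W] J.-L. Waldspurger: {\it Stabilisation de la formule des traces tordue II: int\'egrales orbitales et endoscopie sur un corps local non-archim\'edien; d\'efinitions et \'enonc\'es des r\'esultats}, preprint (2014)

\end{document}
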